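\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\newtheorem{mainthm}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\renewcommand{\theprop}{\Alph{prop}}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\II}{\mathcal I}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\GG}{\mathcal G}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newcommand{\IM}{\operatorname{Im}}

\begin{document}
\title[Multi-solitons with arbitrary Yamabe profiles]{Multi-solitons with Arbitrary Yamabe Profiles for the Energy-Critical Wave Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in dimensions $3$ and $4$ any finite family of finite energy solutions of the Yamabe equation, travelling with arbitrary distinct velocities, is the asymptotic state of a solution of the focusing energy-critical wave equation. The radiation can be taken arbitrarily close to any given free wave. No nondegeneracy, symmetry or decay is assumed of the profiles. We also construct, in every dimension $n\ge3$, solutions of the Yamabe equation with any prescribed order of decay, which answers a question of Duyckaerts, Kenig and Merle. For $n=3,4,5$ these generate multi-solitons without radiation.
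\end{abstract}
\maketitle

\part*{Introduction}

We study the Yamabe equation
\begin{equation}\label{ell}
-\Delta Q=f(Q):=|Q|^{p-1}Q,\qquad p=\frac{n+2}{n-2},\qquad Q\in\dot H^1(\R^n),\quad n\ge3,
\end{equation}
together with the focusing energy-critical wave equation
\begin{equation}\label{wave}
\Box u:=\partial_t^2u-\Delta u=f(u),\qquad \vec u:=(u,\partial_tu)\in\HH:=\dot H^1\times L^2 .
\end{equation}
Let $\Sigma$ be the set of nonzero solutions of \eqref{ell}. Its positive elements form one conformal orbit, that of the ground state \cite{CGS}. Sign-changing elements were found in \cite{D,dPMPP}, and they are far from being classified.

Following Duyckaerts, Kenig and Merle \cite{DKM}, $Q\in\Sigma$ is called \emph{nondegenerate} if the kernel of $-\Delta-f'(Q)$ in $\dot H^1$ is the tangent space to the conformal orbit of $Q$. This has been verified for particular families: by Musso and Wei \cite{MW}, by Medina, Musso and Wei \cite{MMW}, who obtained maximal rank in $\R^4$, and more recently in \cite{LS,NP}. Whether it always holds is unknown.

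These works are motivated by the dynamics of \eqref{wave}. For $|\ell|<1$, let $S_\ell$ be the linear map that multiplies $\ell$ by $(1-|\ell|^2)^{-1/2}$ and fixes $\ell^\perp$. Each $Q\in\Sigma$ gives a soliton $Q(S_\ell(x-t\ell))$. For $n=3,4,5$, every bounded global solution decomposes along a sequence of times into a free wave and finitely many rescaled solitons \cite{DJKM}. Chen, Holmer and Shen showed that the profiles may depend on the sequence \cite{CHS1,CHS2}. For $n=3$ they reduced resolution modulo conformal maps to the isolation of the orbits in $\Sigma$ \cite{CHS3}.

This paper is about the converse problem: \emph{which families of solitons actually occur?}

\begin{definition}
A \emph{configuration} is a finite family $(Q_j,\ell_j)_{j=1}^J$ with $Q_j\in\Sigma$, $|\ell_j|<1$ and $\ell_i\ne\ell_j$ for $i\neq j$. We set
$$y_j:=S_{\ell_j}(x-t\ell_j),\qquad W_j:=Q_j(y_j),\qquad W:=\sum_jW_j .$$
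The configuration is \emph{attained with radiation} $v_L$, a finite energy solution of $\Box v_L=0$, if \eqref{wave} has a solution $u$ on some interval $[T,\infty)$ such that
$$\|\vec u(t)-\vec v_L(t)-\vec W(t)\|_{\HH}\to0\qquad\text{as }t\to+\infty .$$
\end{definition}

Signs, scales, centres and orientations are included in the choice of the $Q_j$.

Multi-solitons of ground states were constructed by Martel and Merle for $n=5$ \cite{MM}, and by Kadar for $n=3$ under conditions on the parameters \cite{K}. Yuan treated nondegenerate excited states with collinear velocities for $n=5$ \cite{Y5}, and a particular excited state derived from \cite{MW} for $n=4$ \cite{Y4}. Two-bubble towers of a special nodal state appear in \cite{CHS4}.

The difficulty is that solitons decay only like $|x|^{2-n}$. Their interaction therefore excites the kernel of the linearized operator, which one then has to know and modulate. Our main result shows that no information on this kernel is needed.

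\begin{mainthm}\label{main}
Let $n\in\{3,4\}$. For every configuration, every finite energy free wave $v_*$ and every $\varepsilon>0$, the configuration is attained with a radiation $v_L$ satisfying $\|\vec v_L(0)-\vec v_*(0)\|_\HH\le\varepsilon$.
\end{mainthm}

Thus, for distinct velocities, there is no constraint on the profiles, the velocities or the number of solitons, and the possible radiations are dense in the energy space. The theorem applies to all of Ding's solutions, and to degenerate solutions if any exist.

The radiation can be dispensed with when the profiles decay fast. Duyckaerts, Kenig and Merle observed that each element of $\Sigma$ behaves at infinity like the Kelvin transform of a homogeneous harmonic polynomial. They asked whether every degree occurs \cite[Remark 3.2]{DKM}. It does.

\begin{mainthm}\label{decay}
For all $n\ge3$ and $d\ge1$ there are $Q\in\Sigma$ and $c>0$ such that
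$$Q(x)=c\,\frac{\IM(x_1+ix_2)^d}{|x|^{n-2+2d}}+O(|x|^{1-n-d})\qquad\text{as }|x|\to\infty .$$
\end{mainthm}

\begin{mainthm}\label{pure}
Let $n\in\{3,4,5\}$. Given distinct velocities $\ell_1,\dots,\ell_J$, there is $D$, depending only on $n$ and the velocities, such that every configuration with these velocities and with $Q_j=O(|x|^{-D})$ for all $j$ is attained with $v_L=0$.
\end{mainthm}

By Theorem \ref{decay}, such configurations exist for all velocities.

To prove Theorem \ref{main} we look for a solution of the form
$$u=W+V+w .$$
The wave $V$ is a screen. Along the axis $x=t\ell_j$ it cancels the field of the other solitons to very high order, so that each soliton behaves as if it were alone. We build it from solutions of an elliptic equation on hyperbolic space with prescribed jets at $J$ points, and it costs arbitrarily little energy. The remaining error is $O(t^{-M})$, with $M$ as large as we please. It is removed by $w$, using a linear estimate that loses a fixed power of $t$ and ignores the kernel.

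\begin{remark}
We do not decide whether $\Sigma$ has degenerate elements or nonisolated orbits. Solitons with equal velocities are not treated. Theorem \ref{main} uses that $f$ is a polynomial, so for $n=5$ we obtain only Theorem \ref{pure}.
\end{remark}

\begin{remark}
Several ingredients have precedents. Expansions in homogeneous functions inside the light cone, closed by an estimate with polynomial loss, are used in \cite{K}. Radiation is used to steer a soliton in \cite{P,CHS1,CHS2}. The localized energy comes from \cite{MM}. Our handling of the exponential modes of a boosted state is modelled on that of C\^ote and Martel for the Klein--Gordon equation \cite{CM}, where solitons decay exponentially. Theorem \ref{decay} uses the equivariant minimization of Ding and Clapp \cite{D,C}. A state with second order zeros, obtained from the Hopf fibration, is used in \cite{CHS4}.
\end{remark}

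For a space-time set $A$ we write
$$\|u\|_{S(A)}:=\|1_Au\|_{L^p_tL^{2p}_x},\qquad \|F\|_{N(A)}:=\|1_AF\|_{L^1_tL^2_x},$$
and we identify an interval $I$ with $I\times\R^n$. Solutions of \eqref{wave} are understood in $C(I;\HH)$, with finite $S$ norm on bounded intervals. For $n=3,4,5$ we use the following facts from \cite[Sections 2 and 3]{DKM}. The Strichartz estimate reads
\begin{equation}\label{str}
\sup_I\|\vec w\|_\HH+\|w\|_{S(I)}\lesssim\|\vec w(t_0)\|_\HH+\|\Box w\|_{N(I)},\qquad t_0\in I .
\end{equation}
Every $Q\in\Sigma$ satisfies $|Q|+\langle x\rangle|\nabla Q|\lesssim\langle x\rangle^{2-n}$. Its Kelvin transform lies in $\Sigma$, and it is smooth if $n=3,4$.

Fix $\delta>0$ so that the balls $B(\ell_j,4\delta)$ are disjoint and lie in the unit ball. Set
$$r_j:=|y_j|,\quad P_j:=f'(W_j),\quad P:=\sum_jP_j,\quad \II_j:=\{|x-t\ell_j|\le3\delta t\},\quad \II:=\bigcup_j\II_j,$$
and let $\OO$ be the complement of $\II$. Note that $|P_j|+\langle r_j\rangle|\nabla P_j|\lesssim\langle r_j\rangle^{-4}$.

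\begin{definition}\label{approx}
$U=W+V$ is an \emph{approximate solution of order} $M$ if $\vec V\in C([T,\infty);\HH)$ and $\|V\|_{S([T,\infty))}<\infty$ for some $T$, and the following hold for large $t$:
\begin{itemize}
\item[(i)] $\|f(U)-\Box U\|_{N([t,\infty))}\lesssim t^{-M}$;
\item[(ii)] in $\II$ one has $V=\bar v+\eta$, where $|f'(W+\bar v)-P|\lesssim t^{-3}$ and $\|\eta\|_{S(\II\cap[t,\infty))}\lesssim t^{-4}$.
\end{itemize}
\end{definition}

Part 1 constructs approximate solutions of every order. Part 2 corrects them to exact solutions and proves Theorems \ref{main} and \ref{pure}. Part 3 proves Theorem \ref{decay}.

\part{Construction of the approximate solution}

In this part $n\in\{3,4\}$, so that $f(u)=u^5$ or $f(u)=u^3$. Our goal is the following.

\begin{prop}\label{PA}
Given $M\ge3$, $v_*$ and $\varepsilon>0$, there are an approximate solution $W+V$ of order $M$ and a free wave $v_L$ such that
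$$\|\vec v_L(0)-\vec v_*(0)\|_\HH\le\varepsilon,\qquad \|\vec V(t)-\vec v_L(t)\|_\HH\to0 .$$
\end{prop}

We fix $m:=2M+8$, taking $M$ to be an integer, and we set
$$\sigma:=t-|x|,\qquad \CC:=\{\sigma>0\},\qquad\CC_s:=\{\sigma\ge s\},\qquad b:=\frac{n-1}2-\frac1{10}.$$
Then $b\le n-2$ and $2pb>n+2$. Also $\sigma\ge\delta t$ in $\II$.

\section{Screening the solitons}

We say that a function has \emph{order} $k$ if it is homogeneous of degree $-k$ in $(t,x)$. Taylor expansion of the Kelvin transform of $Q_j$ at the origin gives
\begin{equation}\label{tail}
W_j=\sum_{k=n-2}^mW_{j,k}+O(r_j^{-m-1})\qquad\text{for }r_j\ge1 .
\end{equation}
Here $W_{j,k}$ is a function of $y_j$ of order $k$, smooth off the axis $A_j:=\{x=t\ell_j\}$, and the expansion may be differentiated.

Let $\hat W_j$ be the sum in \eqref{tail}. Given a polynomial expression in homogeneous functions, we denote by $[\,\cdot\,]_k$ its part of order $k$. Since $\Box W_j=f(W_j)$, we have $\Box W_{j,k}=[f(\hat W_j)]_{k+2}$ for $k\le m$.

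We look for $\bar v=\sum_{k=n-2}^mv_k$, with $v_k$ of order $k$ in $\CC$, solving
\begin{equation}\label{vk}
\Box v_k=F_k:=\Big[f\Big(\sum_j\hat W_j+\bar v\Big)-\sum_jf(\hat W_j)\Big]_{k+2}.
\end{equation}
Every factor has order at least $n-2$, and $(p-1)(n-2)=4$. Hence $F_k$ involves only the $v_i$ with $i\le k-2$, and $F_k=0$ for $k<n$. The field seen by the $j$-th soliton at order $k$ is
$$z_{j,k}:=v_k+\sum_{i\ne j}W_{i,k}.$$
Off $A_j$, equation \eqref{vk} is equivalent to
\begin{equation}\label{zk}
\Box z_{j,k}=G_{j,k}:=\Big[f\Big(\hat W_j+\sum_iz_{j,i}\Big)-f(\hat W_j)\Big]_{k+2}.
\end{equation}

In $\CC$ write $t=\rho\cosh\theta$ and $|x|=\rho\sinh\theta$, so that $\sigma=\rho e^{-\theta}$ and $t\simeq\rho e^\theta$. The surface $\{\rho=1\}$ is the hyperbolic space $\mathbb H^n$, and $A_j$ meets it at a point $o_j$. For a function $\phi$ on $\mathbb H^n$,
$$\Box(\rho^{-k}\phi)=\rho^{-k-2}L_k\phi,\qquad L_k:=-\Delta_{\mathbb H^n}+k(k+1-n).$$
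For $a\in C^\infty(S^{n-1})$, the function
$$\mathcal P_ka(t,x):=\int_{S^{n-1}}a(\omega)(t-x\cdot\omega)^{-k}\,d\omega$$
is a free wave of order $k$ in $\CC$. Let $\psi$ be the angle between $x$ and $\omega$. Then $t-x\cdot\omega\gtrsim\sigma+t\psi^2$. Since $b\le k$ and $2b<n-1$, we get for $k\ge n-2$
\begin{equation}\label{pk}
|\mathcal P_ka|\lesssim t^{-b}\sigma^{b-k}\int_0^\pi\psi^{n-2-2b}\,d\psi\lesssim t^{-b}\sigma^{b-k}.
\end{equation}
The next lemma is proved in the Appendix.

\begin{lemma}\label{jets}
Let $k\ge1$ and $K\ge0$, and let $\phi_j$ solve $L_k\phi_j=0$ near $o_j$, for $j=1,\dots,J$. There is $a\in C^\infty(S^{n-1})$ such that, for every $j$, the restriction of $\mathcal P_ka$ to $\mathbb H^n$ has the same $K$-jet as $\phi_j$ at $o_j$.
\end{lemma}

Call a function \emph{$K$-flat} on $A_j$ if it is $C^K$ near $A_j\cap\CC$ and its derivatives up to order $K$ vanish there. By the Leibniz rule, multiplying a $K$-flat function by a product of the $W_{j,i}$ of total order $s\le K$ gives a $(K-s)$-flat function. Put
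$$K_k:=3m+2-2k\ \ge\ m+2\qquad(k\le m).$$

\begin{lemma}\label{formal}
There are solutions $v_k$ of \eqref{vk}, for $n-2\le k\le m$, which are smooth off the axes and satisfy:
\begin{itemize}
\item[(a)]$z_{j,k}$ is $K_k$-flat on $A_j$;
\item[(b)] $|v_k|\lesssim t^{-b}\sigma^{b-k}$ in $\CC$;
\item[(c)] $v_k=\mathcal P_ka_k+v_k^\flat$, where $a_k$ is smooth and $|\nabla_{t,x}v_k^\flat|\lesssim t^{-n/2}\sigma^{n/2-k-1}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that the $v_i$ with $i<k$ have been constructed.

\emph{The source.} Each monomial of $G_{j,k}$ contains a factor $z_{j,i}$ with $i\le k-2$. Take the largest such $i$. The factors $W_{j,\cdot}$ in the monomial have total order at most $k+2-i$, and
$$K_i-(k+2-i)\ge K_k .$$
So $G_{j,k}$ is $K_k$-flat on $A_j$. In particular $F_k=G_{j,k}-\sum_{i\ne j}\Box W_{i,k}$ extends across $A_j$ as a $C^{K_k}$ function.

Outside $\II$ we have $r_j\gtrsim t$, so a factor of order $i$ is $O(t^{-b}\sigma^{b-i})$. Therefore $|F_k|\lesssim t^{-pb}\sigma^{pb-k-2}$ in $\CC$. On $\mathbb H^n$ this gives
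$$|F_k|\lesssim e^{(k+2-2pb)\theta}\le e^{(k-n)\theta}.$$

\emph{A particular solution.} If $k<n$, take $v_k^\flat=0$. If $k\ge n$, then $k(k+1-n)>0$, and with $\beta=k-n$,
$$L_k\cosh^\beta\theta=(2k-n)\cosh^\beta\theta+\beta(\beta-1)\cosh^{\beta-2}\theta\ \ge\ \cosh^\beta\theta .$$
Solve $L_k\phi=F_k$ with zero boundary values on an exhaustion by balls, and use this barrier. In the limit we obtain a solution on $\mathbb H^n$ with $|\phi|\lesssim e^{(k-n)\theta}$. By interior estimates, $\nabla\phi$ obeys the same bound.

Put $v_k^\flat=\rho^{-k}\phi$. Then $|v_k^\flat|\lesssim t^{-n/2}\sigma^{n/2-k}\le t^{-b}\sigma^{b-k}$. A Cartesian derivative costs a factor $e^\theta/\rho=1/\sigma$, which gives the bound in (c).

\emph{The jets.} Near $o_j$, the restriction $\zeta_j$ of $v_k^\flat+\sum_{i\ne j}W_{i,k}$ to $\mathbb H^n$ solves $L_k\zeta_j=G_{j,k}$. Thus $\zeta_j\in C^{K_k+1}$, and $L_k\zeta_j$ has zero $K_k$-jet at $o_j$.

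Apply the Cauchy--Kovalevskaya theorem on an analytic hypersurface through $o_j$, using as data the Taylor polynomials of the Cauchy data of $\zeta_j$. This gives a local solution of $L_k\phi_j=0$ with the same $K_k$-jet as $\zeta_j$. By Lemma \ref{jets} we can choose $a_k$ so that $\mathcal P_ka_k$ cancels all these jets. This proves (a), and (b) follows from \eqref{pk}.
\end{proof}

\section{Error of the approximation}

For large $t$ consider the tubes $\TT_j:=\{r_j\le\sqrt t\}\subset\II_j$, with union $\TT$. We switch off the interaction in the tubes by setting
$$\GG(V):=1_{\TT^c}f(W+V)-\sum_j1_{\TT_j^c}f(W_j).$$
If $\Box V=\GG(V)$, then $U=W+V$ satisfies
\begin{equation}\label{errU}
f(U)-\Box U=\sum_j1_{\TT_j}\big(f(U)-f(W_j)\big).
\end{equation}
Write $Z_j:=W+\bar v-W_j$.

\begin{lemma}\label{error}
For large $t$ and $s$,
\begin{gather}
|Z_j|\lesssim t^{2-n}(\langle r_j\rangle/t)^{m-1}\quad\text{in }\II_j,\label{Z}\\
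\|\Box\bar v-\GG(\bar v)\|_{N(\CC_s)}\lesssim s^{3-m/2}.\label{ev}
\end{gather}
Moreover, $\|\bar v\|_{S(\CC_s)}\to0$ as $s\to\infty$.
\end{lemma}

\begin{proof}
In $\II_j$ we have $Z_j=\sum_kz_{j,k}+O(t^{-m-1})$ and $|z_{j,k}|\lesssim t^{-k}(r_j/t)^{K_k}$. This gives \eqref{Z}.

For $\sigma\ge1$ we have $|\bar v|\lesssim t^{-b}$, and $pb-n/2>1$. This gives the last assertion.

We claim that $e:=\Box\bar v-\GG(\bar v)$ satisfies
\begin{equation}\label{ept}
|e|\lesssim t^{-pb}\sigma^{pb-m/2}.
\end{equation}

\emph{Inside $\TT_j$.} Here $\sigma\simeq t$ and
$$e=\sum_k\Box z_{j,k}+\sum_{i\ne j}\Box(W_i-\hat W_i).$$
The first sum is $O((r_j/t)^m)=O(t^{-m/2})$ by flatness. The second is $O(t^{-m-3})$.

\emph{Outside the tubes.} Insert \eqref{tail} in $\GG(\bar v)$, counting the remainder as a term of order $m+1$. By \eqref{vk}, the monomials of total order at most $m+2$ cancel with $\Box\bar v$.

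Where $\sigma\ge\delta t$, a factor of order $i$ is $O(t^{-i/2})$, so $|e|\lesssim t^{-(m+3)/2}$. Where $\sigma\le\delta t$, such a factor is $O(t^{-b}\sigma^{b-i})$, so $|e|\lesssim t^{-pb}\sigma^{pb-m-3}$. This proves \eqref{ept}.

Since $m>2pb+1$, estimate \eqref{ept} gives
$$\|e(t)\|_{L^2(|x|\le t-s)}\lesssim t^{-pb+\frac{n-1}2}\,s^{pb-\frac{m-1}2}.$$
Integrating over $t\ge s$ we obtain $s^{(n+2-m)/2}$, and \eqref{ev} follows.
\end{proof}

\section{Proof of Proposition \ref{PA}}

\emph{Choice of the radiation.} Consider the map
$$g\longmapsto\int_{S^{n-1}}g(t-x\cdot\omega,\omega)\,d\omega .$$
Taking the Fourier transform of $g$ in its first variable shows that, up to a constant, this is an isometry from $L^2(S^{n-1};\dot H^{(3-n)/2}(\R))$ onto the finite energy free waves.

Smooth compactly supported $g$ with $\int g(\tau,\omega)\,d\tau=0$ are dense in this space. Hence there is a free wave $\tilde v_*$, within $\varepsilon/2$ of $v_*$, which vanishes in some $\CC_s$.

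Let $\vartheta_k$ be smooth, zero on $(-\infty,0]$, equal to $\tau^{-k}$ on $[1,\infty)$, and of zero integral if $k\ge2$. Then $\vartheta_k\in\dot H^{(3-n)/2}$ for $k\ge n-2$. The free wave $\tilde v_k$ associated with
$$g(\tau,\omega)=a_k(\omega)s_0^{-k}\vartheta_k(\tau/s_0)$$
equals $\mathcal P_ka_k$ in $\CC_{s_0}$, and its energy norm is $O(s_0^{\frac{n-2}2-k})$. For $s_0$ large, $v_L:=\tilde v_*+\sum_k\tilde v_k$ is within $\varepsilon$ of $v_*$, and
\begin{equation}\label{vL}
v_L=\sum_k\mathcal P_ka_k\quad\text{in }\CC_{s_0}.
\end{equation}

\emph{The wave $V$.} We have $\|W_j(t)\|^p_{L^{2p}(r_j>\sqrt t)}\lesssim t^{-(n+4)/4}$, which is integrable. So the $S$ norms of $v_L$ and of $1_{\TT_j^c}W_j$ on $[T,\infty)$ tend to zero as $T\to\infty$. By \eqref{str} and the contraction principle, for $T$ large there is a solution of
$$\Box V=\GG(V)\ \text{ on }[T,\infty),\qquad \|\vec V(t)-\vec v_L(t)\|_\HH\to0,$$
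with small $S([T,\infty))$ norm.

\emph{Comparison with $\bar v$.} Let $\eta:=V-\bar v$ in $\CC_s$, with $s$ large. By \eqref{vL},
$$\eta=(V-v_L)-\sum_kv_k^\flat .$$
By Lemma \ref{formal}(c), the energy of $\eta$ on $\{|x|\le t-s\}$ tends to zero as $t\to\infty$.

Let $\tilde\eta$ solve $\Box\tilde\eta=1_{\CC_s}\Box\eta$, with energy tending to zero at $+\infty$. Then $\eta-\tilde\eta$ is a free wave in $\CC_s$. Its energy on $\{|x|\le t-s\}$ is nondecreasing in $t$ and tends to zero, so it is constant. Since it has finite $S(\CC_s)$ norm, it vanishes. Now \eqref{str} and Lemma \ref{error} give
$$\|\eta\|_{S(\CC_s)}\lesssim\|\GG(V)-\GG(\bar v)\|_{N(\CC_s)}+s^{3-m/2}\lesssim o(1)\|\eta\|_{S(\CC_s)}+s^{3-m/2}.$$
Therefore
\begin{equation}\label{eta}
\|\eta\|_{S(\II\cap[t,\infty))}\lesssim t^{3-m/2}\le t^{-4}.
\end{equation}

\emph{Conclusion.} In $\II_j$ we have $|P_i|\lesssim t^{-4}$ for $i\ne j$. By \eqref{Z},
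$$|f'(W_j+Z_j)-P_j|\lesssim\langle r_j\rangle^{n-6}|Z_j|+|Z_j|^{p-1}\lesssim t^{-4}.$$
Together with \eqref{eta}, this proves (ii) in Definition \ref{approx}.

In $\TT_j$ we have $U-W_j=Z_j+\eta$ and $|Z_j|\lesssim t^{-m/2}$. Hence
$$\|U-W_j\|_{S(\TT_j\cap[t,2t])}\lesssim t^{3-m/2}.$$
Since $\|W_j\|_{S([t,2t])}\lesssim t^{1/p}$, identity \eqref{errU} gives
$$\|f(U)-\Box U\|_{N([t,2t])}\lesssim t^{4-m/2}=t^{-M}.$$
Summing over dyadic intervals proves (i). \qed

\part{The exact solution}

In this part $n\in\{3,4,5\}$. The constants $c_0$, $C_0$, $M_0$ depend only on $n$ and the velocities. All other constants, and the meaning of ``$t$ large'', may also depend on the $Q_j$ and on $M$.

\begin{prop}\label{PB}
There is $M_0\ge6$ with the following property. If $U$ is an approximate solution of order $M\ge M_0$, then \eqref{wave} has a solution $u$, defined for large $t$, with $\|\vec u(t)-\vec U(t)\|_\HH\lesssim t^{1-M}$.
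\end{prop}

The main step is to solve the linear equation
\begin{equation}\label{lin}
\Box w-Pw=F .
\end{equation}
We first introduce the exponential modes and the energy.

Fix $j$, and write $\ell=\ell_j$, $y=y_j$ and $\gamma=(1-|\ell|^2)^{-1/2}$. The time in the rest frame is
$$t':=\gamma(t-\ell\cdot x)=t/\gamma-\ell\cdot y .$$
The operator $-\Delta-f'(Q_j)$ has finitely many negative eigenvalues $-\kappa_a^2$, $a=1,\dots,k$, with orthonormal eigenfunctions $Y_a$. By \cite{A}, $|Y_a|+|\nabla Y_a|\lesssim e^{-\kappa'|y|}$ for every $\kappa'<\kappa_a$. The functions
$$Y_a^\pm:=e^{\pm\kappa_at'}Y_a(y)=e^{\pm\nu_at}\,\Upsilon_a^\pm,\qquad\nu_a:=\kappa_a/\gamma,$$
solve $\Box Y=P_jY$. Each $\Upsilon_a^\pm$ is a function of $x-t\ell$, and it decays exponentially because $|\ell|<1$. Put
$$\alpha_a^\pm:=e^{\mp\nu_at}\int\big(w\,\partial_tY_a^\pm-Y_a^\pm\,\partial_tw\big)\,dx .$$
Let $\alpha=(\alpha^+,\alpha^-)$ collect these numbers over all $j$ and $a$.

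Choose a smooth compactly supported vector field $\lambda$ with $\lambda=\ell_j$ on $B(\ell_j,3\delta)$ and $\sup|\lambda|<1$. Choose smooth functions with $\chi_0^2+\sum_j\chi_j^2=1$, where $\chi_j=1$ on $B(\ell_j,\delta)$ and $\chi_j=0$ outside $B(\ell_j,2\delta)$. All of them are evaluated at $x/t$.

We also use a weight $\mu$, which equals a small positive constant on $\bigcup_j\{|x-t\ell_j|\le R\}$ and equals $1$ elsewhere. That constant and $R$ are fixed in Section \ref{s:coer}. For $\vec w\in H^1\times L^2$ set $z:=\partial_tw+\lambda\cdot\nabla w$ and
$$\FF:=\int\Big(z^2+|\nabla w|^2-(\lambda\cdot\nabla w)^2-Pw^2+\frac{\Lambda}{t^2}\,\mu w^2\Big),\qquad \MM^2:=\FF+C_1|\alpha|^2 .$$
The term $t^{-2}w^2$ replaces orthogonality conditions to the kernel. For suitable constants $\Lambda$ and $C_1$, and $t$ large, three facts hold.

\medskip
\noindent{\bf Fact 1.} We have
$$\MM^2\ge c_0\Big(\int\mu\,(z^2+t^{-2}w^2)+\|\nabla(\chi_0w)\|_2^2\Big)+|\alpha|^2 .$$
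Moreover $\|w\|_2+\|\vec w\|_\HH\lesssim t\MM$.

\medskip
\noindent{\bf Fact 2.} If $w$ solves \eqref{lin}, then $|\dot\FF|\le C_0t^{-1}\MM^2+C\|F\|_2\MM$.

\medskip
\noindent{\bf Fact 3.} If $w$ solves \eqref{lin}, then $|\dot\alpha_a^\pm\pm\nu_a\alpha_a^\pm|\lesssim\|F\|_2+t^{-3}\MM$.

\section{Proof of Fact 1}\label{s:coer}

\emph{One soliton.} Fix $j$. For $\xi=(w,z)\in H^1\times L^2$, with the convention $\partial_tw=z-\ell\cdot\nabla w$, put
$$H_j(\xi):=\|z\|_2^2+\int\big(|\nabla w|^2-(\ell\cdot\nabla w)^2-P_jw^2\big).$$
In the variable $y$, the last integral is $\gamma^{-1}$ times the quadratic form of $-\Delta-f'(Q_j)$. So $H_j$ has negative index $k$. Integration by parts gives
\begin{equation}\label{al}
\alpha_a^\pm(\xi)=\int\big(\pm\nu_aw\Upsilon_a^\pm-2w\,\ell\cdot\nabla\Upsilon_a^\pm-z\Upsilon_a^\pm\big).
\end{equation}
Let $\xi_a^\pm:=(\Upsilon_a^\pm,\pm\nu_a\Upsilon_a^\pm)$. Using the equation for $Y_a^\pm$ we find
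$$H_j(\xi,\xi_a^\pm)=\mp\nu_a\,\alpha_a^\pm(\xi).$$

For two solutions $Y,Y'$ of $\Box Y=P_jY$, the integral $\int(Y\partial_tY'-Y'\partial_tY)$ is the flux of a divergence-free vector field. Between the hyperplanes $\{t=0\}$ and $\{t'=0\}$ we have $|t'|\le|\ell||y|$, so the $Y_a^\pm$ decay exponentially there. We may therefore compute their fluxes in the rest frame, obtaining
\begin{equation}\label{pair}
\alpha_a^\pm(\xi_{a'}^\mp)=\pm2\kappa_a\delta_{aa'},\qquad\alpha_a^\pm(\xi_{a'}^\pm)=0 .
\end{equation}
Thus $H_j$ has signature $(k,k)$ on the span $E$ of the $\xi_a^\pm$. Since its negative index is $k$, it is nonnegative on the $H_j$-orthogonal complement
$$E^\perp=\{\alpha_a^\pm=0\text{ for all }a\}.$$
Write $\xi=\xi_E+\xi_\perp$ for the corresponding decomposition. Then $\|\xi_E\|\lesssim|\alpha(\xi)|$.

Let $\xi=(w,z)\in E^\perp$ and $\zeta:=(0,\mu z)$. By \eqref{al},
$$|H_j(\zeta_E)|\le C\Big(\sum_{a,\pm}\int\mu\,(\Upsilon_a^\pm)^2\Big)\int\mu z^2 .$$
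Fix $\mu$ so that the factor in front of $\int\mu z^2$ is at most $1$, for every $j$. Then $H_j(\zeta_\perp)\le2\int\mu z^2$. The Cauchy--Schwarz inequality on $E^\perp$ gives
$$\Big(\int\mu z^2\Big)^2=H_j(\xi,\zeta_\perp)^2\le2H_j(\xi)\int\mu z^2 .$$
For general $\xi$, apply this to $\xi_\perp$. We obtain
\begin{equation}\label{one}
\int\mu z^2\le4H_j(\xi)+C|\alpha(\xi)|^2 .
\end{equation}

\emph{Localization.} Consider the form $q(X)=|X|^2-(\lambda\cdot X)^2$. Since $\sum_{i\ge0}\chi_i^2=1$,
$$q(\nabla w)=\sum_{i\ge0}q(\nabla(\chi_iw))-w^2\sum_{i\ge0}q(\nabla\chi_i).$$
The last term is at most $C_0t^{-2}w^2$, and it is supported where $\mu=1$. Also $P=\sum_j\chi_j^2P_j+O(t^{-4})$. Taking $\Lambda=C_0+2$, we get for $t$ large
$$\FF\ge\|\chi_0z\|_2^2+c_0\|\nabla(\chi_0w)\|_2^2+\sum_jH_j(\chi_jw,\chi_jz)+t^{-2}\int\mu w^2 .$$

The numbers $\alpha_a^\pm(\chi_jw,\chi_jz)$ differ from the corresponding components of $\alpha$ by $O(e^{-ct})(\|w\|_2+\|z\|_2)$. So \eqref{one} gives the first assertion of Fact 1, for $C_1$ large. The second follows from the first and from $c_0\|\nabla w\|_2^2\le\FF+C\|w\|_2^2$. \qed

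\section{Proof of Facts 2 and 3}

By density we may assume that the data and $F$ are smooth. Let $\mathsf D:=\partial_t+\lambda\cdot\nabla$. Without its last term, $\FF$ equals
$$\int\big((\partial_tw)^2+|\nabla w|^2-Pw^2+2\partial_tw\,\lambda\cdot\nabla w\big).$$
By \eqref{lin}, the time derivative of this quantity is
$$2\int Fz-\int(\mathsf DP+P\operatorname{div}\lambda)\,w^2+O\Big(\int|\nabla_{t,x}\lambda|\,|\nabla_{t,x}w|^2\Big),$$
with a constant depending only on $n$ in the last term.

We have $\mathsf DP_j=(\lambda-\ell_j)\cdot\nabla P_j$. So the coefficient of $w^2$ is $O(t^{-5})$, and the second term is $O(t^{-3}\MM^2)$. Next, $|\nabla_{t,x}\lambda|\le C_0/t$, and $\chi_0=\mu=1$ on the support of $\nabla_{t,x}\lambda$. By Fact 1, the third term is at most $C_0t^{-1}\MM^2$.

Finally $\mathsf D\mu=0$, so
$$\frac d{dt}\int\mu w^2=\int\mu\,(2wz+w^2\operatorname{div}\lambda).$$
By Fact 1, the derivative of the last term of $\FF$ is also at most $C_0t^{-1}\MM^2$ in absolute value. This proves Fact 2.

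For Fact 3, differentiate the definition of $\alpha_a^\pm$:
$$\dot\alpha_a^\pm\pm\nu_a\alpha_a^\pm=-\int\Upsilon_a^\pm\big(F+(P-P_j)w\big).$$
Then use $\|\Upsilon_a^\pm(P-P_j)\|_2\lesssim t^{-4}$ and $\|w\|_2\lesssim t\MM$. \qed

\section{Solving the linear problem}

On $[T,\infty)$ define
\begin{align*}
\|F\|_{**}&:=\sup_{t\ge T}t^M\|F\|_{N([t,\infty))},\\
\|w\|_*&:=\sup_{t\ge T}\Big(t^{M-1}\big(\|w(t)\|_2+\|\vec w(t)\|_\HH\big)+t^{M-2}\|w\|_{S([t,2t])}+t^M\|w\|_{S(\OO\cap[t,2t])}\Big).
\end{align*}

\begin{lemma}\label{solve}
Let $M\ge C_0+1$, with $C_0$ as in Fact 2. For $T$ large there is a linear map $F\mapsto w=\mathcal SF$ solving \eqref{lin} on $[T,\infty)$, with $\|w\|_*\le C\|F\|_{**}$ and $C$ independent of $T$.
\end{lemma}

\begin{proof}
\emph{An a priori estimate.} Let $w$ solve \eqref{lin} on $[T,T']$ with $\alpha^+(T)=0$. Put $\mathbb M:=\sup_{[T,T']}t^M\MM$. Integrate Fact 3 forward for $\alpha^+$ and backward for $\alpha^-$. For $T$ large this gives
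\begin{equation}\label{modes}
\begin{aligned}
|\alpha^+(t)|&\lesssim t^{-M}\big(\|F\|_{**}+T^{-3}\mathbb M\big),\\
|\alpha^-(t)|&\lesssim\MM(T')+t^{-M}\big(\|F\|_{**}+T^{-3}\mathbb M\big).
\end{aligned}
\end{equation}
Integrating Fact 2 backward gives
$$\FF(t)\le\MM(T')^2+t^{-2M}\Big(\frac{C_0}{2M}\mathbb M^2+C\|F\|_{**}\mathbb M\Big).$$
If $M\ge C_0$ and $T$ is large, we can absorb the terms in $\mathbb M^2$, and we obtain
\begin{equation}\label{apriori}
\mathbb M\lesssim\|F\|_{**}+T'^{\,M}\MM(T').
\end{equation}

\emph{A boundary value problem.} Prescribe at time $T'$ the Cauchy data of
$$\sum_{j,a}\beta_{j,a}\,e^{\nu_{j,a}T'}\,Y^-_{j,a}.$$
By \eqref{pair} and the exponential decay of the $\Upsilon_a^\pm$,
$$\MM(T')\lesssim|\beta|\lesssim|\alpha^+(T')| .$$
If $\alpha^+(T)=0$, then \eqref{modes} and \eqref{apriori} give $\mathbb M\lesssim\|F\|_{**}$.

Taking $F=0$, we see that the linear map $\beta\mapsto\alpha^+(T)$ is injective, hence bijective. So for each $F$ there is exactly one $\beta$ with $\alpha^+(T)=0$. The corresponding solution $w_{T'}$ is linear in $F$.

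For $T''>T'$, the difference $w_{T''}-w_{T'}$ solves the homogeneous equation on $[T,T']$. By \eqref{apriori} with $M-1$ in place of $M$, it satisfies
$$\sup_{[T,T']}t^{M-1}\MM\lesssim\|F\|_{**}/T' .$$
Hence $w_{T'}$ converges, as $T'\to\infty$, to a solution $w$ with $\MM\lesssim t^{-M}\|F\|_{**}$.

\emph{The norm $\|w\|_*$.} The first term is bounded by Fact 1. The second follows from \eqref{str}, since $\|Pw\|_2\lesssim t\MM$.

For the third, let $\chi(x/t)$ be a smooth cutoff which equals $1$ on $\OO$ and vanishes when $x/t\in\bigcup_jB(\ell_j,2\delta)$. On its support $\chi_0=\mu=1$. So Fact 1 gives
$$\|\nabla_{t,x}(\chi w)\|_2\lesssim\MM,\qquad\|\Box(\chi w)\|_2\lesssim\|F\|_2+t^{-1}\MM .$$
Apply \eqref{str} to $\chi w$ on $[t,2t]$.
\end{proof}

\section{Final argument}

\begin{proof}[Proof of Proposition \ref{PB}]
Take $M_0=\max(6,C_0+1)$. The function $u=U+w$ solves \eqref{wave} if
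\begin{equation}\label{fix}
w=\mathcal S\Big(f(U)-\Box U+(f'(U)-P)w+\mathcal R(w)\Big),
\end{equation}
where $\mathcal R(w):=f(U+w)-f(U)-f'(U)w$. By (i), $\|f(U)-\Box U\|_{**}$ is bounded uniformly in $T$.

Let $I=[t,2t]$, so that $\|U\|_{S(I)}\lesssim t^{1/p}$. In the outer region, H\"older's inequality gives
\begin{align*}
\|(f'(U)-P)w\|_{N(\OO\cap I)}&\lesssim\Big(\|V\|_{S(I)}+\sum_j\|W_j\|_{S(\OO\cap I)}\Big)^{p-1}\|w\|_{S(\OO\cap I)}\\
&=o(1)\,t^{-M}\|w\|_* .
\end{align*}
In the inner region we use (ii) and
$$|f'(U)-f'(W+\bar v)|\lesssim(|U|+|\eta|)^{p-2}|\eta| .$$
This gives
$$\|(f'(U)-P)w\|_{N(\II\cap I)}\lesssim\big(t\cdot t^{-3}\cdot t^{1-M}+t\cdot t^{-4}\cdot t^{2-M}\big)\|w\|_*\lesssim t^{-M-1}\|w\|_* .$$

Finally, since $p>2$,
$$|\mathcal R(w)-\mathcal R(\tilde w)|\lesssim(|U|+|w|+|\tilde w|)^{p-2}(|w|+|\tilde w|)\,|w-\tilde w| .$$
For $w,\tilde w$ in a fixed ball, the $N(I)$ norm of this difference is $O(t^{5-2M})\|w-\tilde w\|_*$, and $5-2M\le-M-1$.

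Summing over dyadic intervals, we see that for $T$ large the right side of \eqref{fix} is a contraction of a ball in the norm $\|\cdot\|_*$. Its fixed point gives $u$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Apply Proposition \ref{PA} with an integer $M\ge M_0$, and then Proposition \ref{PB}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{pure}]
Let $D=M_0+1$, which depends only on $n$ and the velocities, and take $V=\bar v=\eta=0$. We have
$$\Big|f(W)-\sum_jf(W_j)\Big|\lesssim\sum_{i\ne j}|W_j|^{p-1}|W_i| ,$$
and $r_i+r_j\gtrsim t$ for $i\neq j$. So $\|f(W)-\Box W\|_2\lesssim t^{-D}$, which gives (i) with $M=M_0$. In $\II_j$ the other solitons are $O(t^{-D})$, which gives (ii). Proposition \ref{PB} applies.
\end{proof}

\part{Solutions with prescribed decay}

We prove Theorem \ref{decay}. Stereographic projection identifies $\Sigma$ with the set of nonzero solutions of
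\begin{equation}\label{sph}
-\Delta_{S^n}q+\tfrac{n(n-2)}4\,q=f(q).
\end{equation}
Write points of $S^n$ as $(z_1,z_2,\xi)\in\mathbb C^2\times\R^{n-3}$, and put
$$R_\varphi(z_1,z_2,\xi):=(e^{i\varphi}z_1,e^{-id\varphi}z_2,\xi),\qquad\tau(z_1,z_2,\xi):=(\bar z_1,\bar z_2,\xi),\qquad\Theta:=\IM(z_1^dz_2).$$
Let $X$ be the space of $q\in H^1(S^n)$ with $q\circ R_\varphi=q$ for all $\varphi$ and $q\circ\tau=-q$. It contains $\Theta$, and its smooth elements are dense. We minimize the Sobolev quotient associated with \eqref{sph} over $X$.

\emph{The sign.} If $z_1^dz_2$ is real and nonzero, then $\tau$ sends the point to another point of its $R_\varphi$-orbit. By continuity, every smooth $q\in X$ vanishes on $\{\Theta=0\}$. So $|q|\operatorname{sgn}\Theta$ lies in $X$ and has the same quotient as $q$. We may thus take a normalized minimizing sequence with $q_k\Theta\ge0$.

\emph{Compactness.} By concentration compactness \cite{G}, the sequence has a nonzero weak limit after recentring at points $x_k$ and rescaling by factors $\lambda_k$.

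Suppose that the distance from $x_k$ to the fixed set of the rotations is not $O(\lambda_k)$. Then the points $R_\varphi x_k$ carry arbitrarily many disjoint copies of the same mass, which is impossible.

For $n=3$ there are no fixed points, so concentration is excluded and $q_k$ itself has a nonzero weak limit. For $n\ge4$, project stereographically from a fixed point onto $\mathbb C^2\times\R^{n-4}$. We may take $x_k\in\{0\}\times\R^{n-4}$, and the corresponding translations and dilations preserve $X$ and the sign condition.

In both cases the Brezis--Lieb lemma shows that the weak limit is a minimizer. By symmetric criticality, a positive multiple $q$ of it solves \eqref{sph}, and $q\Theta\ge0$.

\emph{The leading term.} Use stereographic coordinates centred at $(0,1,0)$, with $x_1+ix_2$ a positive multiple of $z_1$. In these coordinates $q$ becomes some $\tilde Q\in\Sigma$, and
$$\Theta=c\,\Pi+O(|x|^{d+1}),\qquad\Pi:=\IM(x_1+ix_2)^d,\quad c>0 .$$
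Since $|\Delta\tilde Q|\lesssim|\tilde Q|$, strong unique continuation and Bers's theorem \cite{B} give
$$\tilde Q=\Pi'+O(|x|^{k+1}),$$
where $\Pi'\ne0$ is a homogeneous harmonic polynomial of some degree $k$.

The sign condition implies $\Pi\,\Pi'\ge0$, so $\int_{S^{n-1}}\Pi\,\Pi'>0$. Spherical harmonics of different degrees are orthogonal, so $k=d$. Moreover, $\Pi'$ vanishes on the $d$ hyperplanes across which $\Pi$ changes sign. Hence $\Pi'$ is a positive multiple of $\Pi$. The Kelvin transform of $\tilde Q$ is the required solution. \qed

\part*{Appendix}

\begin{proof}[Proof of Lemma \ref{jets}]
The families of $K$-jets at $o_1,\dots,o_J$ of local solutions of $L_k\phi=0$ form a finite-dimensional space. The jets of the functions $\mathcal P_ka$ form a subspace of it. It is enough to show that this subspace is dense.

Take small disjoint closed balls around the $o_j$. The complement of their union is connected, and $L_k$ is elliptic with analytic coefficients. By the Runge theorem of Lax and Malgrange \cite{L,M}, every solution near these balls is a uniform limit on them of solutions defined on all of $\mathbb H^n$. By interior estimates, the jets converge too.

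A global solution is the $C^\infty_{\rm loc}$ limit of the partial sums of its expansion in spherical harmonics about $\theta=0$. Each term has the form $h_l(\theta)Y(\omega)$, where $Y$ is a spherical harmonic of degree $l$. The function $h_l$ is the regular solution of an ordinary differential equation, which determines it up to a constant.

By the Funk--Hecke formula, the restriction of $\mathcal P_kY$ to $\mathbb H^n$ has the same form. It is not zero, because the term of degree $l$ in the Taylor series of $\mathcal P_kY(1,x)$ is
$$\frac{k(k+1)\cdots(k+l-1)}{l!}\int_{S^{n-1}}Y(\omega)(x\cdot\omega)^l\,d\omega\not\equiv0 .$$
So every partial sum has the form $\mathcal P_ka$ with $a$ smooth.
\end{proof}

\end{document}
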